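\documentclass[a4paper,12pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cfcn}{\mathbf{c}}
\newcommand{\lie}{\mathfrak}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bs}{\backslash}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\title{Resonances and Scattering Poles\\ in Geometrically Finite Quotients of Rank One}
\author{Claude}
\date{Autonomous unpublished manuscript}

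\begin{document}
\maketitle

\begin{abstract}
We continue the resolvent of the Laplacian meromorphically to the whole plane on every geometrically finite quotient of a real, complex, quaternionic or octonionic hyperbolic space. No condition on the cusps is needed, and the poles have finite rank. In infinite volume, the boundary value map identifies the polar part of the resolvent with the nonlocal polar part of the scattering matrix, for poles of any order. The only exceptions are finitely many negative integers attached to $L^2$-eigenvalues. There we express the defect in terms of eigenfunctions, and an example shows that it need not vanish.
\end{abstract}

\section{Introduction}

The equality of resonances and scattering poles, counted with multiplicity, is due to Guillop\'e and Zworski \cite{GZ} for surfaces, and to Borthwick and Perry \cite{BP} and Guillarmou \cite{Gui} for asymptotically real hyperbolic manifolds. Hansen, Hilgert and Parthasarathy \cite[Theorem 7.1]{HHP} proved it for all Riemannian symmetric spaces $X$ of noncompact type and rank one. They also showed that a boundary value map carries the range of a residue of the resolvent isomorphically onto that of the scattering matrix. Delarue and Hilgert \cite{DH} extended this to convex cocompact quotients $\Gamma\bs X$, under three restrictions: $X$ is not the octonionic plane, the nonpositive half-integers are excluded as spectral parameters, and the isomorphism is obtained for simple poles only. In this paper we remove these restrictions, and we allow arbitrary cusps.

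In this generality the resonances first have to be defined. Guillarmou and Mazzeo \cite{GM} continued the resolvent on geometrically finite real hyperbolic manifolds. Bunke and Olbrich \cite{BO00,BO12} treated convex cocompact groups; for the octonionic plane their method needs a small critical exponent. In \cite{BOgf} they continued the Eisenstein series and the scattering matrix for geometrically finite groups. That paper does not study the resolvent, excludes the octonionic plane, and assumes the cusps to be regular, which is a genuine condition over the quaternions. Theorem~\ref{thm-resolvent} below gives the continuation of the resolvent for every torsion-free geometrically finite group in rank one.

The proof uses neither a parametrix nor the embedding into larger spaces employed by Bunke and Olbrich. We study the operator $\Theta_s$ which sums a function on the closed ball over $\Gamma$; on the boundary this is their push-down. A smooth partition of unity yields an identity $\Theta_s=A_s+\Theta_s\cL_s$, where $A_s$ is explicit and $\cL_s$ is a transfer operator with contracting branches. Fredholm theory then continues $\Theta_s$. Three known ideas enter: expansion near the limit set as in Sullivan \cite{Sul}, Ruelle's bound for transfer operators on $C^\ell$ \cite{Rue}, and Mayer's treatment of a parabolic fixed point by Taylor expansion \cite{May}.

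Our main result is Theorem~\ref{thm-main}. Write the spectral parameter as $\rho^2-\lambda^2$, and assume that $\Gamma\bs X$ has infinite volume. As in \cite{HHP}, the scattering matrix is a boundary value of the resolvent in both variables. At $\lambda\in\N_0$ it has a local pole, inherited from the Knapp--Stein intertwiner. Once this is subtracted, the boundary value map is an isomorphism between the polar parts, so that orders, multiplicities and Jordan structures agree. This can fail only at $\lambda=-k$, where $k<\rho$ is a positive integer and $\rho^2-k^2$ is an $L^2$-eigenvalue. At these points the difference of the multiplicities is given by a space of eigenfunctions which the boundary value map does not see. Example~\ref{example} shows that the unrestricted equality is false.

Section~\ref{sect-Poisson} collects the facts about $X$ that we need. In Section~\ref{sect-Poincare} we continue $\Theta_s$, and in Section~\ref{sect-Resolvent} the resolvent. The kernel of the boundary value map is studied in Section~\ref{sect-Boundary}. Section~\ref{sect-Scatt} contains the definition of the scattering matrix and the main theorem. A lemma on sums over parabolic groups is proved in the appendix.

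\section{Poisson Transformation}\label{sect-Poisson}

Let $X=G/K$ be a symmetric space of noncompact type and rank one, where $G=KAN$ is the identity component of the isometry group. Let $M$ be the centralizer of $A$ in $K$, and $o$ the origin. We scale the metric so that the short root $\alpha$ has length one, and write $L$ for the positive Laplacian. Put $\rho=m_\alpha/2+m_{2\alpha}$ and, throughout,
\[ s=\rho+\lambda. \]
The parameter of \cite{HHP} is $\zeta=-i\lambda$. Measures are normalized as in that paper, and $\N=\{1,2,\dots\}$.

We use the ball model and its Cayley transform; see \cite{ADY,CDKR}. The compactification $\bar X=X\cup\partial X$ is a closed Euclidean unit ball centred at $o$. The group $G$ acts on it real analytically, and $K$ acts orthogonally. The boundary is defined by
\[ u(x)=\tfrac14(1-|x|^2)=(2\cosh d(o,x))^{-2}. \]
Any boundary point can be rotated to the fixed point $\infty$ of $MAN$. There are analytic coordinates $(n,h)=(v,z,h)\in N\times[0,\infty)$ on $\bar X\setminus\{\infty\}$, where $N\cong\lie n=\lie v\oplus\lie z$ is at most two-step nilpotent and $o=(0,0,1)$. The group $MN$ acts affinely on $n$ and preserves $h$, while $A$ acts by $(v,z,h)\mapsto(\varepsilon v,\varepsilon^2z,\varepsilon^2h)$. One has
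\begin{gather*}
(2\cosh d(x,x'))^2=D(x,x')/(hh'),\\
D(x,x')=\big(h+h'+\tfrac14|v-v'|^2\big)^2+\big|z-z'+\tfrac12[v,v']\big|^2 .
\end{gather*}
With $D(x)=D(x,o)$ this gives $u=h/D$. Assign the weights $1,2,2$ to $v,z,h$. The Euclidean components of $x-\infty$ are of the form $P/D$, with polynomials $P$ of weighted degree at most $3$. In particular $|x-\infty|\lesssim D(x)^{-1/4}$. Finally,
\begin{equation}\label{eq-Laplace}
-L=4\big((h\partial_h)^2-\rho h\partial_h+h\Delta_{\lie v}+h^2\Delta_{\lie z}\big),
\end{equation}
where $\Delta_{\lie v}$ and $\Delta_{\lie z}$ are left invariant differential operators on $N$.

For $g\in G$ the function $j_g=(u\circ g)/u$ is analytic and positive on $\bar X$. Define
\[ \pi_s(g)F=j_g^{s/2}\,F\circ g,\qquad\text{so that}\quad (u^{s/2}F)\circ g=u^{s/2}\pi_s(g)F. \]

\begin{lemma}\label{lem-contract}
Let $C\subset\bar X$ be compact and $U$ a neighbourhood of $C$. Suppose that $g^{-1}o\notin U$ and that $d=d(o,go)$ is large. Then, uniformly on $C$, we have $j_g\asymp e^{-2d}$ and $|gx-go|=O(e^{-d})$. Each derivative of positive order of $g$ is $O(e^{-d})$, and each such derivative of $\log j_g$ is $O(1)$.
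\end{lemma}
\begin{proof}
Write $g=kak'$, where $k,k'\in K$ and $a$ is the dilation with $\varepsilon=e^{-d}$. Since $a^{-1}o$ is close to $\infty$, the set $k'C$ lies in a fixed compact subset of $\bar X\setminus\{\infty\}$. There $a$ is linear and $j_a=\varepsilon^2D/(D\circ a)$.
\end{proof}

The function
\[ q(x,x')=(2\cosh d(x,x'))^2u(x)u(x')=\frac{D(x,x')}{D(x)D(x')} \]
is invariant under the diagonal action of $K$. Hence it is analytic on $\bar X\times\bar X$, and it vanishes only on the diagonal of $\partial X$. The Poisson transform $P_\lambda$ has the kernel
\[ P_\lambda(x,b)=\big(u(x)/q(x,b)\big)^{s/2},\qquad \pi_s(g)P_\lambda(gx,\cdot)=P_\lambda(x,\cdot). \]
Let $\lambda>0$. Then $P_\lambda$ is a bijection from $\cD'(\partial X)$ onto the space of solutions of $(L-\rho^2+\lambda^2)w=0$ which grow at most exponentially in $d(o,x)$ \cite[Theorem 6.4]{HHP}. The Fatou theorem recalled in \cite[Section 2]{HHP} holds in $C^\infty(\partial X)$ by $K$-equivariance. Its transpose states that $u^{(\lambda-\rho)/2}P_\lambda T$, restricted to spheres about $o$, tends to $\cfcn(\lambda)T$ in $\cD'(\partial X)$. Here $\cfcn$ is Harish-Chandra's function.

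The resolvent $R_X(\lambda)=(L-\rho^2+\lambda^2)^{-1}$, $\RE\lambda>0$, continues meromorphically to $\C$. Its poles are simple, have finite rank, and lie in $\RE\lambda<0$ \cite{MW,HP,HHP}. Writing $u'=u(x')$, its kernel is $r_\lambda=(uu')^{s/2}\hat r_\lambda$, with
\begin{equation}\label{eq-free}
\hat r_\lambda=\frac{q^{-s/2}}{2\lambda\cfcn(\lambda)}\;
{}_2F_1\Big(\frac s2,\frac{m_\alpha+2+2\lambda}{4};1+\lambda;\frac{4uu'}{q}\Big).
\end{equation}
This is the Jacobi function of the second kind \cite{Koo}. Thus $\hat r_\lambda$ is analytic off the diagonal of $\bar X\times\bar X$, and $u^{-s/2}R_X(\lambda)$ is a meromorphic family of operators $C_c^\infty(X)\to C^\infty(\bar X)$. Near any $\lambda_0\in\C$ we can therefore write
\begin{equation}\label{eq-free-split}
\hat r_\lambda=\hat r^0_\lambda+\frac{\varpi}{\lambda-\lambda_0},\qquad \varpi\in C^\infty(\bar X)\otimes C^\infty(\bar X),
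\end{equation}
with $\hat r^0_\lambda$ holomorphic. Tensor products are algebraic.

The scattering matrix $S_X(\lambda)$ of \cite{HHP} is $\cfcn(\lambda)^{-1}$ times the Knapp--Stein intertwiner from $\pi_{\rho-\lambda}$ to $\pi_{\rho+\lambda}$. For $\RE\lambda<0$, the operator $S_X/2\lambda$ has the integrable kernel $\hat r_\lambda|_{\partial X\times\partial X}$. On $N$, the singular factor of this kernel is $(|v|^4/16+|z|^2)^{-s/2}$. It is homogeneous and even in $v$, so its continuation has only simple poles, located at $\lambda\in\N_0$, with residues supported at the origin. Hence
\begin{equation}\label{eq-free-S}
\frac{S_X(\lambda)}{2\lambda}=\frac{\varpi|_{\partial X\times\partial X}+\cD_X}{\lambda-\lambda_0}+\text{holomorphic},
\end{equation}
where $\cD_X$ is a differential operator which vanishes unless $\lambda_0\in\N_0$.

\section{Poincar\'e Series}\label{sect-Poincare}

Let $\Gamma\subset G$ be discrete and torsion-free, with limit set $\Lambda$, and put $\Omega=\partial X\setminus\Lambda$. A point $\xi\in\Lambda$ is \emph{conical} if there are $g_i\in\Gamma$ such that $g_io\to\xi$ and such that $g_i^{-1}\xi$ and $g_i^{-1}o$ have different limits. A point $p\in\Lambda$ is \emph{bounded parabolic} if its stabilizer $\Gamma_p$ is infinite, preserves the horospheres at $p$, and acts cocompactly on $\Lambda\setminus\{p\}$. It has \emph{maximal rank} if $\Gamma_p$ acts cocompactly on $\partial X\setminus\{p\}$. From now on $\Gamma$ is \emph{geometrically finite}: every limit point is conical or bounded parabolic \cite{Bow95}.

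For $F\in C^\infty(\bar X)$ set
\[ \Theta_sF=\sum_{\gamma\in\Gamma}\pi_s(\gamma)F,\qquad \Theta^p_sF=\sum_{\gamma\in\Gamma_p}\pi_s(\gamma)F. \]
By Lemma~\ref{lem-contract}, for $\RE s>2\rho$ these series converge in $C^\infty(X\cup\Omega)$ and in $C^\infty(\bar X\setminus\{p\})$, respectively. We call a meromorphic family of operators \emph{finitely meromorphic} if its polar Laurent coefficients have finite rank. On $C^\ell(\bar X)$ we use the norm $\|F\|_\ell=\sum_{i\le\ell}\sup\|\nabla^iF\|$, formed with Euclidean derivatives and operator norms.

\begin{lemma}\label{lem-cusp}
Let $p=\infty$ be bounded parabolic, and put $|\gamma|=e^{d(o,\gamma o)/2}$. There is an integer $Q\le2\rho$, with equality exactly for maximal rank, such that the following hold.
\begin{enumerate}
\item[(a)] $\#\{\gamma\in\Gamma_p:|\gamma|\le r\}=O(r^Q)$ as $r\to\infty$.
\item[(b)] $\Theta^p_s:C^\ell(\bar X)\to C^\ell(\bar X\setminus\{p\})$ continues meromorphically to $2\RE s>Q-\ell$. On the subspace of functions whose $\ell$-jet vanishes at $p$, the series converges absolutely in this half-plane, in the norm of operators into $C^\ell(C)$ for each compact $C$, and locally uniformly in $s$. In particular $\Theta^p_s$ is finitely meromorphic.
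\item[(c)] For $h\ge1$, $n$ in a compact set, and $s$ in a compact subset of this half-plane without poles,
\[ |u^{s/2}\Theta^p_sF|(n,h)\lesssim\|F\|_\ell\,h^{(Q-\RE s)/2}. \]
\end{enumerate}
\end{lemma}

The proof is given in the appendix.

\begin{lemma}\label{lem-finite}
Let $p$ be bounded parabolic and not conical. Let $Z\subset\bar X\setminus\{p\}$ be closed, $\Gamma_p$-invariant and disjoint from $\Lambda$. If $C\subset X\cup\Omega$ is compact, then $\gamma C$ meets $Z$ for only finitely many cosets $\Gamma_p\gamma$.
\end{lemma}
\begin{proof}
If $\Lambda=\{p\}$ then $\Gamma=\Gamma_p$. Otherwise suppose that there are infinitely many such cosets $\Gamma_p\gamma_i$. We pass to subsequences freely. Let $\gamma_i^{-1}p\to a$, and pick $\xi\in\Lambda\setminus\{a\}$. Then $\gamma_i\xi\ne p$ for large $i$. So we may choose the representatives such that $\gamma_i\xi$ stays in a compact subset of $\Lambda\setminus\{p\}$.

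Let $\gamma_io\to\eta$ and $\gamma_i^{-1}o\to b$. Both points lie in $\Lambda$, and by Lemma~\ref{lem-contract}, $\gamma_i\to\eta$ locally uniformly on $\bar X\setminus\{b\}$. As $\gamma_iC$ meets $Z$, we get $\eta=p$. As $\gamma_i\xi$ does not tend to $p$, we get $b=\xi\ne a$. Thus $p$ is conical, a contradiction.
\end{proof}

\begin{theorem}\label{thm-Theta}
The family $\Theta_s:C^\infty(\bar X)\to C^\infty(X\cup\Omega)$ has a finitely meromorphic continuation to $\C$.
\end{theorem}
\begin{proof}
\emph{Step 1: a partition of unity.} Say that $g$ \emph{contracts} on a set if $\|\nabla g\|\le1/2$ and $j_g\le1/2$ there. Let $\xi$ be conical, with the sequence $g_i$ from the definition. Choose a compact neighbourhood $C$ of $\lim g_i^{-1}\xi$ which avoids $\lim g_i^{-1}o$, and apply Lemma~\ref{lem-contract}. This gives $g_\xi\in\Gamma$ and a neighbourhood $U_\xi$ of $\xi$ in $\bar X$ such that $g_\xi$ contracts on $g_\xi^{-1}U_\xi$.

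Every other limit point $p$ is bounded parabolic. Choose $0\le\psi_p\in C_c^\infty(\bar X\setminus\{p\})$ such that $\Psi_p=\sum_{\gamma\in\Gamma_p}\psi_p\circ\gamma$ equals $1$ near $\Lambda\setminus\{p\}$. Put $Z_p=\supp(1-\Psi_p)\subset\bar X\setminus\{p\}$. All but finitely many $\gamma\in\Gamma_p$ contract on $\supp\psi_p$. Let $U_p$ be a neighbourhood of $p$ which misses $\gamma\supp\psi_p$ for each of the remaining $\gamma$.

Finitely many of the sets $U_\xi$ and $U_p$ cover $\Lambda$. From now on $\xi$ and $p$ range over the corresponding points. Take a subordinate smooth partition of unity
\[ 1=\chi_0+\sum_\xi\chi_\xi+\sum_p\chi_p,\qquad \chi_0\in C_c^\infty(X\cup\Omega). \]

\emph{Step 2: the basic identity.} Define
\begin{align*}
\cL_sF&=\sum_\xi\pi_s(g_\xi)(\chi_\xi F)+\sum_p\psi_p\Theta^p_s(\chi_pF),\\
A_sF&=\sum_{\gamma\in\Gamma}\pi_s(\gamma)(\chi_0F)+\sum_p\ \sum_{\gamma\in\Gamma_p\bs\Gamma}\pi_s(\gamma)\big[(1-\Psi_p)\Theta^p_s(\chi_pF)\big].
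\end{align*}
Let $\RE s>2\rho$, so that all series converge absolutely. We have $\Theta_s\pi_s(g_\xi)=\Theta_s$ and $\Theta_s=\sum_{\Gamma_p\bs\Gamma}\pi_s(\gamma)\Theta^p_s$. Moreover $\Psi_p\Theta^p_sF=\Theta^p_s(\psi_p\Theta^p_sF)$, because $\Theta^p_sF$ is invariant under $\pi_s(\Gamma_p)$. Hence
\begin{equation}\label{eq-basic}
\Theta_s=A_s+\Theta_s\cL_s .
\end{equation}
Fix a large disc $|s|<R_0$, and let $\ell>2\rho+2R_0$. By Lemma~\ref{lem-cusp}, $\cL_s$ is finitely meromorphic in this disc as a family of operators on $C^\ell(\bar X)$. By Lemma~\ref{lem-finite} the sums in $A_s$ are locally finite. So $A_s:C^\ell(\bar X)\to C^\ell(X\cup\Omega)$ is finitely meromorphic too.

\emph{Step 3: inverting $1-\cL_s$.} Formally, $\cL_s$ is a sum of branches $F\mapsto w_g\,F\circ g$. The weights $w_g$ depend on $s$ but not on $\ell$, and $g$ contracts on $\supp w_g$. Let $\theta_g\le1/2$ be the supremum of $\|\nabla g\|$ on $\supp w_g$. The chain rule gives
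\[ \|w_g\,F\circ g\|_\ell\le\sup|w_g|\,\theta_g^\ell\,\|F\|_\ell+c_{g,\ell}\|F\|_{\ell-1}. \]
For the parabolic branches, Lemma~\ref{lem-contract} gives $\sup|w_g|\lesssim|g|^{2R_0}$ and $\theta_g\lesssim|g|^{-2}$. By Lemma~\ref{lem-cusp}(a) and dominated convergence, for all large $\ell$,
\[ \sum_g\sup|w_g|\,\theta_g^\ell\le1/4\qquad(|s|<R_0). \]
Let $C^\ell_0$ be the subspace of functions whose $\ell$-jets vanish at the points $p$. It has finite codimension. On $C^\ell_0$ the sum of the branches converges in norm, so a tail of it has norm at most $1/4$. Therefore
\[ \|\cL_sF\|_\ell\le\tfrac12\|F\|_\ell+c\|F\|_{\ell-1},\qquad F\in C^\ell_0 . \]
The inclusion $C^\ell\subset C^{\ell-1}$ is compact. So $1-\tau\cL_s:C^\ell_0\to C^\ell$ has closed range and finite-dimensional kernel for $0\le\tau\le1$, and its index does not depend on $\tau$. It follows that $1-\cL_s$, and the constant term of its Laurent series at any pole, are Fredholm of index zero on $C^\ell(\bar X)$.

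Since $j_g\le1/2$ on $\supp w_g$, we have $\sum_g\sup|w_g|\to0$ as $s\to+\infty$. So if $R_0$ is large, the disc contains a real point at which $1-\cL_s$ is injective, hence invertible. By the meromorphic Fredholm theorem \cite{GS}, $(1-\cL_s)^{-1}$ is finitely meromorphic in the disc. Now \eqref{eq-basic} gives the continuation
\begin{equation}\label{eq-Theta}
\Theta_s=A_s(1-\cL_s)^{-1}:C^\ell(\bar X)\to C^\ell(X\cup\Omega).
\end{equation}
The continuations for different $\ell$ and $R_0$ agree on the dense subspace $C^\infty(\bar X)$. This proves the theorem.
\end{proof}

Since $\Theta_s(uF)=u\,\Theta_{s+2}F$, the operator $\Theta_s$ also maps $C^\infty(\partial X)$ to $C^\infty(\Omega)$. We record two further consequences of \eqref{eq-Theta}.

\begin{lemma}\label{lem-horoball}
The $\Gamma$-translates of $\supp\chi_0$ and of the sets $Z_p$ cover $X\cup\Omega$. For each of the points $p$, placed at $\infty$, the estimate of Lemma~\ref{lem-cusp}(c) holds for $\Theta_s$ in place of $\Theta^p_s$, provided that $h$ and $\ell$ are large and $s$ avoids a discrete set.
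\end{lemma}
\begin{proof}
For large real $s$ the function $\Theta_s1$ is positive and lies in the range of $A_s$. This gives the first claim.

The set $Z_p$ contains a horoball at $p$. By Lemma~\ref{lem-finite} it contains only finitely many $\Gamma_p$-orbits of points of $\Gamma o$. So some horoball at $p$ misses $\Gamma o$. If $\cH$ is a much smaller horoball at $p$, then all $\gamma\cH$ are far from $o$. Thus $\gamma\cH$ lies in a uniformly small Euclidean neighbourhood of $\gamma p$, and in particular it misses $\supp\chi_0$.

Let $p'$ be one of the chosen parabolic points. If $\gamma p\ne p'$, an element of $\Gamma_{p'}$ moves $\gamma p$ into a fixed compact subset of $\Lambda\setminus\{p'\}$. So $\gamma\cH$ misses $Z_{p'}$. If $\gamma p=p'$, then $\Psi_{p'}=0$ on $\gamma\cH$ and $\pi_s(\gamma)\Theta^{p'}_s=\Theta^p_s\pi_s(\gamma)$. Hence on $\cH$,
\[ \Theta_sF=\Theta^p_s\sum_{p'\in\Gamma p}\pi_s(\gamma_{p'})\chi_{p'}(1-\cL_s)^{-1}F,\qquad \gamma_{p'}p=p', \]
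where the sum is finite. Lemma~\ref{lem-cusp}(c) applies.
\end{proof}

\section{Resolvent}\label{sect-Resolvent}

Put $Y=\Gamma\bs X$ and $\bar Y=\Gamma\bs(X\cup\Omega)$. We identify functions on these spaces with their lifts. Fix a smooth defining function $u_\Gamma$ of the boundary of $\bar Y$, positive on $Y$, and put $\omega=u_\Gamma/u$. Let $R(\lambda)=(L-\rho^2+\lambda^2)^{-1}$ on $L^2(Y)$, for $\RE\lambda>\rho$.

\begin{theorem}\label{thm-resolvent}
The family $u_\Gamma^{-s/2}R(\lambda):C_c^\infty(Y)\to C^\infty(\bar Y)$ has a finitely meromorphic continuation to $\C$. At each $\lambda_0$, the polar part $\Pi(\lambda)$ of $u_\Gamma^{-s/2}R(\lambda)u_\Gamma^{-s/2}$ has a symmetric kernel with coefficients in $V\otimes V$, for some finite-dimensional space $V\subset C^\infty(\bar Y)$.
\end{theorem}
\begin{proof}
Write $f=\sum_\gamma\tilde f\circ\gamma$, where $\tilde f\in C_c^\infty(X)$ is obtained from $f$ by a fixed partition of unity. For $\RE\lambda>\rho$ the kernel $r_\lambda(o,\cdot)$ is integrable. So $\sum_\gamma(R_X\tilde f)\circ\gamma$ lies in $L^2(Y)$ and equals $R(\lambda)f$. That is,
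\begin{equation}\label{eq-R}
R(\lambda)f=u^{s/2}\,\Theta_s\big(u^{-s/2}R_X(\lambda)\tilde f\big).
\end{equation}
The right-hand side is a composition of finitely meromorphic families, which proves the first claim.

Let $C\subset X\cup\Omega$ be compact, and let $\kappa\in C_c^\infty(X\cup\Omega)$ equal $1$ near $C$. For $x'\in C$, \eqref{eq-free-split} and \eqref{eq-R} show that the kernel of $u^{-s/2}Ru^{-s/2}$ is
\begin{equation}\label{eq-split}
\Theta_s\Big[(1-\kappa)\hat r^0_\lambda(\cdot,x')+\frac{\varpi(\cdot,x')}{\lambda-\lambda_0}\Big]
+\sum_{\gamma\in\Gamma}\pi_s(\gamma)\big[\kappa\,\hat r^0_\lambda(\cdot,x')\big].
\end{equation}
The last sum is locally finite and holomorphic near $\lambda_0$. The first term is smooth in both variables up to the boundary. As functions of the first variable, its polar coefficients lie in a finite-dimensional space independent of $x'$ and $C$. These properties survive multiplication by $(\omega(x)\omega(x'))^{-s/2}$. Symmetry follows by continuation from $\RE\lambda>\rho$.
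\end{proof}

The poles of $R$ are the \emph{resonances}. To compare poles of higher order, we attach to a family $A(\lambda)$ which is finitely meromorphic at $\lambda_0$ the space
\[ \cM(A)=\{\text{polar part at $\lambda_0$ of }A(\lambda)f(\lambda):\ f\text{ a polynomial in }\lambda\}. \]
It is finite-dimensional, and multiplication by $\lambda-\lambda_0$ acts nilpotently on it. Its dimension is the \emph{multiplicity} of the pole. The sizes of the Jordan blocks are the \emph{partial multiplicities}, and the largest of them is the order of the pole. For a simple pole, $\cM(A)$ is identified with the range of $\Res A$.

For $\lambda_0\neq0$ the multiplicity of a resonance is the usual one, namely the rank of $\Res R$. Indeed, $\lambda^2$ is then a local coordinate, and multiplication by $\rho^2-\lambda^2$ acts on $\cM(R)$ as $L$ does, on either side of $R$. So each class has a representative with constant $f$, and it is determined by its residue.

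\section{Boundary Values}\label{sect-Boundary}

From now on $\Omega\ne\emptyset$, that is, $Y$ has infinite volume. Let $B_\Gamma$ be the disjoint union of $\Gamma\bs\Omega$ and the finite set of cusps of maximal rank. It carries the invariant measure $\omega^\rho\,db$ on $\Gamma\bs\Omega$ and counting measure on the cusps.

A cusp $p$ of maximal rank has a neighbourhood in $Y$ which is foliated by compact quotients of horospheres \cite{Bow95}. Label these by a Busemann function $t$, normalized so that the volume element is $e^{-2\rho t}dt$ times a probability measure on the leaves. On averages over the leaves, $L$ acts as $-\partial_t^2+2\rho\partial_t$. Above the support of $f$, the average of $R(\lambda)f$ is a multiple of $e^{(\rho-\lambda)t}$. This holds for $\RE\lambda>\rho$ by square integrability, and for all $\lambda$ by continuation.

We define the \emph{boundary value} $\beta R(\lambda)f\in C^\infty(B_\Gamma)$ as follows. On $\Gamma\bs\Omega$ it is the restriction of $u_\Gamma^{-s/2}R(\lambda)f$. At a cusp $p$ it is $\langle\mu_{p,t},R(\lambda)f\rangle$ for large $t$, where $\mu_{p,t}$ is $e^{(\lambda-\rho)t}$ times the probability measure on the leaf $t$. By variation of constants, using any other leaf changes this number by an entire function of $\lambda$. So for polar parts we may use one fixed leaf.

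If $R(\lambda)f(\lambda)$ is holomorphic, then so is its boundary value. Hence $\beta$ is well defined on $\cM(R)$. Denote its kernel by $\cN$.

\begin{lemma}\label{lem-UC}
Let $w$ be an eigenfunction of $L$ on $X$. Suppose that near some $b\in\partial X$ it is smooth up to the boundary and vanishes there to infinite order. Then $w=0$.
\end{lemma}
\begin{proof}
Write the eigenvalue as $\rho^2-\lambda^2$ with $\RE\lambda\ge0$. Let $\chi$ be a cut-off function with small support, equal to $1$ near $b$, and put $f=[L,\chi]w$. Both $\chi w$ and $f$ vanish to infinite order at $\partial X$. So Green's formula gives
\[ u^{-s/2}\chi w(x)=\int_X\hat r_\lambda(x,x')\,u(x')^{s/2}f(x')\,dx'. \]
Since $b\notin\supp f$, formula \eqref{eq-free} shows that the right-hand side is analytic near $b$, up to the boundary. It vanishes to infinite order at $b$, hence near $b$. As $w$ is analytic in $X$, it is zero.
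\end{proof}

\begin{proposition}\label{prop-kernel}
If $\lambda_0\notin-\N$, then $\cN=0$. If $\lambda_0=-k$ with $k\in\N$, then every element of $\cN$ has the form $w/(\lambda+k)$, where $w\in L^2(Y)$ and $Lw=(\rho^2-k^2)w$.
\end{proposition}
\begin{proof}
Suppose that $R(\lambda)f(\lambda)$ has a pole of order $l\ge1$ at $\lambda_0$, and that its boundary value is holomorphic. The leading Laurent coefficient $w\neq0$ is an eigenfunction. Near a point of $\Omega$, expand $h^{-s/2}Rf\sim\sum_{i\ge0}h^iF_i(\lambda,n)$. By \eqref{eq-Laplace},
\[ i(i+\lambda)F_i+\Delta_{\lie v}F_{i-1}+\Delta_{\lie z}F_{i-2}=0\qquad(i\geq1,\ F_{-1}=0), \]
and $F_0$ is holomorphic. If $\lambda_0\notin-\N$, all $F_i$ are holomorphic, which contradicts Lemma~\ref{lem-UC}. If $\lambda_0=-k$, then $F_i$ is holomorphic for $i<k$ and has at most a simple pole for $i\ge k$. Lemma~\ref{lem-UC} then forces $l=1$, and
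\begin{equation}\label{eq-decay}
w\in u^{\sigma/2}C^\infty(X\cup\Omega),\qquad \sigma:=\rho+k .
\end{equation}
Thus $w$ is square integrable on compact subsets of $\bar Y$. By Lemma~\ref{lem-horoball}, it remains to show that $w$ is square integrable on each $\Gamma_p\bs Z_p$.

\emph{Step 1: $w$ is a Poisson transform.} Let $0\le\kappa\in C_c^\infty(X)$ be radial and nonzero. By the mean value property, $\int_Xw\cdot(\kappa\circ g^{-1})\,dx$ is a fixed positive multiple of $w(go)$. By symmetry of $R$ and \eqref{eq-R},
\[ \int_X(Rf)\cdot(\kappa\circ g^{-1})\,dx=\int_Yf\cdot u^{s/2}\Theta_s\pi_s(g^{-1})\big(u^{-s/2}R_X\kappa\big)\,dx. \]
The norm of $\pi_s(g^{-1})$ on $C^\ell(\bar X)$ grows at most exponentially in $d(o,go)$. Integrating over a small circle about $\lambda=-k$, we see that the same is true of $w(go)$. So $w=P_kT$ for a distribution $T$, which is invariant under $\pi_\sigma(\Gamma)$ by injectivity of $P_k$. By \eqref{eq-decay} and the Fatou theorem, $\supp T\subset\Lambda$.

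\emph{Step 2: splitting $T$ at $p=\infty$.} Since $2\sigma>Q$, the series $\Theta^p_\sigma$ converges on all smooth functions. Define $T_1$ by $\langle T_1,F\rangle=\langle T,\psi_p\Theta^p_\sigma F\rangle$. If $p\notin\supp F$, invariance gives $\langle T_1,F\rangle=\langle T,\Psi_pF\rangle=\langle T,F\rangle$. So $T-T_1$ is supported at $p$.

For $b\in N$ we have $D(x)q(x,b)=D(x,b)/D(b)$. Hence, for every $b\in\partial X$, the function $D(x)q(x,b)$ is a polynomial in $(n,h)$ of bounded degree. It depends smoothly on $b$, and it equals $1$ for $b=p$. Differentiating $P_k(x,b)=h^{\sigma/2}(Dq)^{-\sigma/2}$ at $b=p$, we obtain
\begin{equation}\label{eq-w}
w=w_1+h^{\sigma/2}\Phi(n,h),\qquad w_1=P_kT_1=\sum_{\gamma\in\Gamma_p}P_k(\psi_pT)\circ\gamma,
\end{equation}
with a $\Gamma_p$-invariant polynomial $\Phi$.

\emph{Step 3: $w_1$ is square integrable.} The compact set $Z_p\cup\{p\}$ is disjoint from $\supp(\psi_pT)$. So $|P_k(\psi_pT)|\lesssim u^{\sigma/2}$ on $Z_p$, and therefore
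\begin{equation}\label{eq-w1}
|w_1|\lesssim u^{\sigma/2}\Theta^p_\sigma1\quad\text{on }Z_p .
\end{equation}
We have $u^{\sigma/2}\lesssim r_k(o,\cdot)$. The kernel of $R_X(k)^2=-(2k)^{-1}\partial_\lambda R_X|_{\lambda=k}$ is $O(de^{-\sigma d})$ at large distance $d$. Unfolding and using Lemma~\ref{lem-cusp}(a), we get
\[ \int_{\Gamma_p\bs X}\big(u^{\sigma/2}\Theta^p_\sigma1\big)^2dx=\sum_{\gamma\in\Gamma_p}\int_Xu^{\sigma/2}(u\circ\gamma)^{\sigma/2}dx
\lesssim\sum_{\gamma\in\Gamma_p}\frac{1+\log|\gamma|}{|\gamma|^{2\sigma}}<\infty. \]

\emph{Step 4: $\Phi=0$.} Let $h\to\infty$ with $n$ bounded. By \eqref{eq-w1} and Lemma~\ref{lem-cusp}(c), $w_1=o(h^{\sigma/2})$.

Suppose that $Q<2\rho$. Apply Lemma~\ref{lem-horoball} to \eqref{eq-R} on the circle $|\lambda+k|=\varepsilon$. This gives $w=O(h^{(Q-\rho+k+\varepsilon)/2})$, which is $o(h^{\sigma/2})$ for small $\varepsilon$. So $\Phi(n,h)\to0$ for every $n$, and $\Phi=0$.

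Suppose that $Q=2\rho$. Then $\Gamma_p$ is cocompact on $N$, so the invariant polynomial $\Phi$ does not depend on $n$. The boundary value of $Rf$ at the cusp $p$ is holomorphic, so $w$ has average zero on high leaves. Averaging \eqref{eq-w} gives $\Phi(h)\to0$, and again $\Phi=0$.
\end{proof}

\section{Scattering Poles}\label{sect-Scatt}

Following \cite{HHP}, we define the Eisenstein operator and the scattering matrix by
\[ E(\lambda)=2\lambda(\beta R(\lambda))',\qquad S(\lambda)=\beta E(\lambda):C_c^\infty(B_\Gamma)\to C^\infty(B_\Gamma), \]
where the prime denotes the transpose. Here $\beta$ extracts the outgoing term. This needs explanation only on the diagonal blocks.

On $\Gamma\bs\Omega$, write $\varphi=\sum_\gamma\tilde\varphi\circ\gamma$ with $\tilde\varphi\in C_c^\infty(\Omega)$, and put
\begin{equation}\label{eq-S}
S(\lambda)\varphi|_{\Gamma\bs\Omega}=\omega^{-s/2}\,\Theta_sS_X(\lambda)\big(\omega^{(\rho-\lambda)/2}\tilde\varphi\big).
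\end{equation}
This does not depend on $\tilde\varphi$, because $S_X$ is an intertwiner. Off the diagonal, its kernel is the boundary restriction of $2\lambda u_\Gamma^{-s/2}Ru_\Gamma^{-s/2}$. Up to normalization and transposition, \eqref{eq-S} is the definition of Bunke and Olbrich \cite{BO00}.

At a cusp $p$ of maximal rank, the Eisenstein series equals $2\lambda R\mu_{p,t}$ below the leaf $t$. Solving the equation for the averages shows that its average on a leaf $t'<t$ is $e^{(\rho+\lambda)t'}+S_{pp}e^{(\rho-\lambda)t'}$. This defines $S_{pp}$, and
\begin{equation}\label{eq-Spp}
S_{pp}/2\lambda=\langle\mu_{p,t'},R\mu_{p,t}\rangle-e^{2\lambda t'}/2\lambda .
\end{equation}
By Theorems~\ref{thm-Theta} and \ref{thm-resolvent}, $E$ and $S$ are meromorphic on $\C$. The poles of $S$ are the \emph{scattering poles}.

Fix $\lambda_0$, and let $\Pi$ and $V$ be as in Theorem~\ref{thm-resolvent}. We regard $\Pi(\lambda)$ as a map $V^*\to V$. Define the holomorphic family $\mathsf b(\lambda):V\to C^\infty(B_\Gamma)$ by $\mathsf b(\lambda)F=\beta(u_\Gamma^{s/2}F)$, using a fixed leaf in each cusp.

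\begin{lemma}\label{lem-S}
Near $\lambda_0$,
\[ \frac{S(\lambda)}{2\lambda}=\mathsf b(\lambda)\Pi(\lambda)\mathsf b(\lambda)'+\frac{\cD}{\lambda-\lambda_0}+\text{holomorphic}, \]
where $\cD$ is a differential operator on $B_\Gamma$ which vanishes unless $\lambda_0\in\N_0$.
\end{lemma}
\begin{proof}
Insert \eqref{eq-free-S} into \eqref{eq-S}, and split the holomorphic part with a cut-off $\kappa$ equal to $1$ near $\supp\tilde\varphi$. This reproduces the first term of \eqref{eq-split}, restricted to the boundary, and a locally finite holomorphic sum. The remaining term is $(\lambda-\lambda_0)^{-1}\Theta_s\cD_X$ applied to a function of compact support in $\Omega$. It is a locally finite sum, and its residue is a differential operator. The blocks which involve a cusp are obtained by pairing the kernel of $R$ with measures $\mu_{p,t}$, so their polar parts come from $\Pi$. The one additional pole is the last term of \eqref{eq-Spp}, at $\lambda=0$.
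\end{proof}

We remove the local pole by setting $S^\natural=S/2\lambda-\cD/(\lambda-\lambda_0)$. For $\lambda_0\notin\N_0$ we have $\cM(S^\natural)=\cM(S)$. Let $m(\lambda_0)$ and $\nu(\lambda_0)$ be the multiplicities of $R$ and $S^\natural$. Note that $\nu$ counts the poles of the geometric scattering matrix, whereas \cite{Gui} uses the logarithmic residue of a renormalized operator. Put
\[ \cE=\{-k:\ k\in\N,\ \rho^2-k^2\text{ is an eigenvalue of $L$ on }L^2(Y)\}. \]
The eigenvalues of $L$ are positive, because the volume is infinite. So $\cE$ is a finite subset of $(-\rho,0)$. It is empty for trivial $\Gamma$, and for $\rho\le1$. On $\cM(R)$ we use the bilinear form
\[ (Rf_1,Rf_2)=\Res_{\lambda=\lambda_0}\int_Y(R(\lambda)f_1(\lambda))\,f_2(\lambda)\,dx . \]

\begin{theorem}\label{thm-main}
Let $X$ be any Riemannian symmetric space of noncompact type and rank one. Let $\Gamma$ be torsion-free and geometrically finite, with $\Gamma\bs X$ of infinite volume. Let $\lambda_0\in\C$.
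\begin{enumerate}
\item[(a)] If $\lambda_0\notin\cE$, then $\beta$ maps $\cM(R)$ isomorphically onto $\cM(S^\natural)$, and it commutes with multiplication by $\lambda$. So $R$ and $S^\natural$ have the same order of pole, the same finite multiplicity and the same partial multiplicities at $\lambda_0$. In particular, outside $\cE\cup\N_0$ the scattering poles are exactly the resonances, and at a simple pole $\beta$ maps the range of $\Res R$ isomorphically onto the range of $\Res S$.
\item[(b)] If $\lambda_0=-k\in\cE$, then the residue embeds $\cN=\ker\beta$ into $\ker_{L^2}(L-\rho^2+k^2)$, and $\beta$ induces an isomorphism
\[ \cN^\perp/(\cN\cap\cN^\perp)\cong\cM(S). \]
Consequently
\[ m(-k)-\nu(-k)=\dim\cN+\dim(\cN\cap\cN^\perp)\le2\dim\ker_{L^2}(L-\rho^2+k^2). \]
\end{enumerate}
\end{theorem}
\begin{proof}
Multiplication by $u_\Gamma^{s/2}$ is holomorphically invertible, and every element of $V^*$ is represented by a function in $C_c^\infty(Y)$. So we may identify $\cM(R)$ with $\cM(\Pi)$. Then $\beta$ becomes $\mathsf b$, and the form becomes $(W,\Pi\eta)=\Res\langle W,\eta\rangle$, for $W\in\cM(\Pi)$ and holomorphic $V^*$-valued $\eta$. By symmetry of $\Pi$ the form is well defined and symmetric. It is nondegenerate, because $\Res\langle W,\eta\rangle=0$ for all $\eta$ forces the polar part $W$ to vanish.

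Let $\cM_1\subset\cM(\Pi)$ consist of the classes of $\Pi\mathsf b'\varphi$, where $\varphi$ is a polynomial with values in $C_c^\infty(B_\Gamma)$. Since
\[ (W,\Pi\mathsf b'\varphi)=\Res\langle\mathsf bW,\varphi\rangle, \]
we have $\cM_1^\perp=\cN$, and hence $\cM_1=\cN^\perp$. By Lemma~\ref{lem-S}, $\cM(S^\natural)=\mathsf b\,\cM_1$. Thus at every $\lambda_0$ the map $\beta$ induces an isomorphism
\[ \cN^\perp/(\cN\cap\cN^\perp)\cong\cM(S^\natural), \]
and $\dim\cN^\perp=m(\lambda_0)-\dim\cN$. Both (a) and (b) now follow from Proposition~\ref{prop-kernel}.
\end{proof}

The set $\cE$ cannot be omitted from the theorem, even for convex cocompact groups.

\begin{example}\label{example}
Let $X$ be real hyperbolic $5$-space, so that $\rho=2$. Let $\Gamma$ be a torsion-free cocompact lattice of $\mathrm{SO}_0(4,1)$, acting on $X$ in the standard way. Then $Y=\R\times\Sigma$, with metric $dr^2+\cosh^2r\,g_\Sigma$ and $\Sigma$ compact. On functions of $r$, conjugation by $\cosh^2r$ turns $L-\rho^2+\lambda^2$ into $-\partial_r^2-2\cosh^{-2}r+\lambda^2$. This operator annihilates $e^{\mp\lambda r}(\lambda\pm\tanh r)$, and its Green function is
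\[ \frac{e^{-\lambda|r-r'|}\,(\lambda+\tanh r_>)(\lambda-\tanh r_<)}{2\lambda(\lambda^2-1)},\qquad r_>=\max(r,r'),\quad r_<=\min(r,r'). \]
At $\lambda=-1$ it has the nonzero residue $(4\cosh r\cosh r')^{-1}$. As $r\to\pm\infty$, however, the leading coefficient contains the factor $\lambda+1$. So the boundary values are holomorphic at $\lambda=-1$. Therefore $\cN\ne0$ and $m(-1)>\nu(-1)$. The invisible resonant state is $\cosh^{-3}r$, an $L^2$-eigenfunction with eigenvalue $3$.
\end{example}

\appendix
\section{Proof of Lemma~\ref{lem-cusp}}

It suffices to treat a subgroup of finite index in $\Gamma_p\subset MN$, since the full sum is a finite sum of translates of the smaller one. We first choose a convenient subgroup.

The group $\Gamma_p$ is virtually nilpotent \cite{Bow93}. Pass to a nilpotent subgroup of finite index whose Zariski closure in $\mathrm{GL}(\lie g_\C)$ is connected. This closure is the direct product of a unipotent group and a torus \cite[Theorem 10.6]{Bor}. So the two factors of the Jordan decomposition $\gamma=\gamma_u\gamma_{ss}$ are homomorphisms. Every element of $MN$ is conjugate under $N$ to a commuting product of elements of $M$ and $N$. Hence $\gamma_u\in N$, and the $\gamma_{ss}$ lie in a compact abelian subgroup $\mathbb T\subset MN$. As $\Gamma_p$ is discrete and torsion-free, $\gamma\mapsto\gamma_u$ is an isomorphism onto a discrete subgroup $\Gamma_u\subset N$.

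Let $\lie l_1$ be the additive group generated by $\log\Gamma_u$. Since $N$ is at most two-step nilpotent, $\exp[W,W']$ is the commutator of $\exp W$ and $\exp W'$, and
\[ \exp\Big(2\sum_iW_i\Big)=\prod_i\exp(2W_i)\prod_{i<j}\exp(-2[W_i,W_j]). \]
So $[\lie l_1,\lie l_1]\subset\lie l_1$ and $2\lie l_1\subset\log\Gamma_u$. It follows that $\lie l=4\lie l_1$ is a lattice in a subalgebra $\lie n_p\subset\lie n$, and that $\exp\lie l$ is a group. This group is cocompact in $\exp\lie n_p$ \cite[Chapter II]{Rag}, so it has finite index in $\Gamma_u$. For $W,W'\in\lie l$, the element $\exp\frac12[W,W']$ is a commutator in $\Gamma_u$. We may therefore assume that the group consists of the elements
\[ \gamma=\exp(W)\,t(W),\qquad W\in\lie l, \]
where $t:(\lie l,+)\to\mathbb T$ is a homomorphism.

Let $V_1$ be the projection of $\lie n_p$ to $\lie v$, and let $V_2=\lie n_p\cap\lie z$. Write $W=a+\tau(a)+b$ with $a\in V_1$, $b\in V_2$ and a fixed linear map $\tau:V_1\to\lie z$. Put
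\[ Q=\dim V_1+2\dim V_2 . \]
Then $Q\le2\rho$, with equality exactly when $\lie n_p=\lie n$, that is, for maximal rank. Put $H=1+h$, and give $a,b,H$ the weights $1,2,2$. If $x=(n,h)$ and $t(W)n=(v',z')$, then
\[ D(\gamma x)=\big(H+\tfrac14|a+v'|^2\big)^2+\big|b+\tau(a)+z'+\tfrac12[a,v']\big|^2=D_0+D_1, \]
where
\[ D_0(W,H)=\big(H+\tfrac14|a|^2\big)^2+|b|^2 . \]
The remainder $D_1$ is a polynomial in $(a,b,H)$ of weighted degree at most $3$, whose coefficients are polynomials in $t(W)n$. For $n$ in a compact set and $h\geq0$ we have $D(\gamma x)\asymp D_0$. In particular $|\gamma|\asymp1+|a|+|b|^{1/2}$. Counting lattice points gives (a), and also
\begin{equation}\label{eq-count}
\sum_{W\in\lie l}D_0(W,H)^{-\vartheta}\lesssim H^{Q/2-2\vartheta}\qquad(4\vartheta>Q,\ H\ge1).
\end{equation}

Put $Z_s(x)=\sum_\gamma D(\gamma x)^{-s/2}F(\gamma x)$. Then $\Theta^p_sF=D^{s/2}Z_s$ and $u^{s/2}\Theta^p_sF=h^{s/2}Z_s$. So (c) amounts to the bound
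\begin{equation}\label{eq-Z}
|Z_s|\lesssim\|F\|_\ell\,H^{Q/2-\RE s}.
\end{equation}
By Taylor's formula at $p$, it is enough to consider functions with vanishing $\ell$-jet and monomials.

\emph{Vanishing jet.} In this case $|\nabla^iF(\gamma x)|\lesssim\|F\|_\ell\,D(\gamma x)^{-(\ell-i)/4}$ for $i\le\ell$. Together with Lemma~\ref{lem-contract}, this bounds the $C^\ell$-norm of $\pi_s(\gamma)F$ on a compact subset of $\bar X\setminus\{p\}$ by a multiple of $\|F\|_\ell|\gamma|^{-2\RE s-\ell}$. By (a) this is summable for $2\RE s>Q-\ell$. The bound \eqref{eq-Z} follows from the case $i=0$ and \eqref{eq-count}.

\emph{Monomials.} A monomial of degree $e$ in the components of $x-p$ has the form $F=P/D^e$, with $P$ of weighted degree at most $4e$. Put $\vartheta=e+s/2$. Taylor's formula gives
\[ P(\gamma x)D(\gamma x)^{-\vartheta}=\sum_{i<I}\binom{-\vartheta}{i}P(\gamma x)\,D_1^iD_0^{-\vartheta-i}+O\big(D_0^{-\RE s/2-I/4}\big). \]
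The same remainder estimate holds for all derivatives in $(n,h)$, since these do not raise the weighted degree. By \eqref{eq-count}, the sum of the remainders is holomorphic for $2\RE s>Q-I$ and satisfies \eqref{eq-Z}.

The compact abelian group $\mathbb T$ acts affinely on $N$. So every polynomial in $t(W)n$ is a \emph{finite} sum of unitary characters of $\lie l$ times polynomials in $n$. Thus no small divisors occur, and we are left with finitely many series
\begin{equation}\label{eq-series}
\sum_{W\in\lie l}e^{-\sqrt{-1}\,\langle\xi_0,W\rangle}\,\mu(W,H)\,D_0(W,H)^{-\vartheta-i},
\end{equation}
where $\xi_0$ is a real linear form and $\mu$ is a monomial in $(a,b,H)$ of weighted degree $e'\le4e+3i$.

Put $f_s=\mu(\cdot,1)D_0(\cdot,1)^{-\vartheta-i}$, and let $\delta_r$ denote the weighted dilations of $(a,b)$ and of the dual variables. For large $\RE s$, Poisson summation turns \eqref{eq-series} into a constant times
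\[ H^{(e'+Q)/2-2\vartheta-2i}\sum_{\xi\in\xi_0+\lie l^*}\hat f_s(\delta_{\sqrt H}\,\xi). \]
Each differentiation lowers the weighted order of $f_s$ by at least one. Integration by parts therefore shows that, for $\xi\ne0$, the value $\hat f_s(\xi)$ is entire in $s$ and decreases rapidly as $|\xi|\to\infty$. So the terms with $\xi\neq0$ have an entire sum, which is bounded for $H\ge1$ locally uniformly in $s$.

If $\xi=0$ occurs, it contributes $\int f_s$. This integral continues meromorphically to $\C$, as one sees by expanding $f_s$ at infinity into homogeneous terms and using polar coordinates. The exponent of $H$ has real part at most $Q/2-\RE s$, which gives \eqref{eq-Z}. Derivatives of \eqref{eq-series} with respect to $H$ are finite sums of series of the same kind, so the continuation is smooth in $x$. Since $I$ is arbitrary, (b) and (c) follow. \qed

\end{document}
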